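\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\what}{\widehat}
\newcommand{\wti}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Heis}{Heis}

\begin{document}
\title{Two-sided Grothendieck rigidity of 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a homomorphism between finitely generated residually finite groups which induces an isomorphism of profinite completions is itself an isomorphism, provided that one of the two groups is a 3-manifold group. This answers two questions of Jaikin-Zapirain and Lubotzky.
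\end{abstract}

\maketitle

\section{Introduction}

We write $\what{\pi}$ for the profinite completion of a group $\pi$. The following problem has its origin in Grothendieck's paper \cite{Gr70}.

\begin{problem}\label{problem}
Let $f\colon\Lambda\to\Gamma$ be a homomorphism of finitely generated residually finite groups such that $\what{f}\colon\what{\Lambda}\to\what{\Gamma}$ is an isomorphism. Which hypotheses on $\Lambda$ or on $\Gamma$ force $f$ to be an isomorphism?
\end{problem}

Such an $f$ is always injective. Platonov--Tavgen' \cite{PT86} found examples in which it is not surjective, and Bridson--Grunewald \cite{BG04} found examples in which moreover both groups are finitely presented. A hypothesis can be imposed at either end of $f$, and we follow Jaikin-Zapirain--Lubotzky \cite{JL24} in distinguishing the two cases.

\begin{definition}
A finitely generated residually finite group $\pi$ is \emph{right Grothendieck rigid} if every $f$ as in Problem~\ref{problem} with $\Gamma=\pi$ is an isomorphism. It is \emph{left Grothendieck rigid} if every such $f$ with $\Lambda=\pi$ is an isomorphism.
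\end{definition}

Right rigidity is the notion that Long--Reid \cite{LR11} called Grothendieck rigidity. They proved it for the groups of closed geometric and of finite-volume hyperbolic 3-manifolds. Cavendish \cite{Ca12} treated closed irreducible 3-manifolds, Boileau--Friedl \cite{BF17} treated compact orientable irreducible 3-manifolds with empty or toroidal boundary, and finally Sun \cite{Su23} treated all finitely generated 3-manifold groups. In these results $\Lambda$ is a subgroup of a 3-manifold group, so there is a 3-manifold at both ends of $f$.

For left rigidity nothing is given about $\Gamma$, not even a finite presentation. Jaikin-Zapirain--Lubotzky \cite[Corollary~1.2]{JL24} deduced from Grothendieck's work that free groups, surface groups and $S$-arithmetic groups are left Grothendieck rigid. They asked whether this is also true for non-arithmetic lattices in $\operatorname{SL}_2(\mathbb{C})$ and for fundamental groups of compact 3-manifolds \cite[Section~4, Questions~1(a) and~1(b)]{JL24}. We answer both questions affirmatively.

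\begin{theorem}\label{thm:main}
Every finitely generated 3-manifold group is both left and right Grothendieck rigid. The same holds for every group that contains such a group with finite index, in particular for every lattice in $\operatorname{SL}_2(\mathbb{C})$.
\end{theorem}

The proof does not use the earlier results on right rigidity. The statement is also of a different nature from Xu's recent theorem \cite{Xu26} that lattices in $\operatorname{PSL}_2(\mathbb{C})$ are determined by their profinite completions, since there both groups are assumed to be lattices.

Grothendieck showed that if $\what{f}$ is an isomorphism, then $\Lambda$ and $\Gamma$ have the same linear representations, see \cite[Theorem~1.1]{JL24}. We obtain Theorem~\ref{thm:main} from the analogous statement for homomorphisms to 3-manifold groups.

\begin{theorem}\label{thm:extension}
Let $f\colon\Lambda\to\Gamma$ be a homomorphism of finitely generated groups such that $\what{f}$ is an isomorphism. Let $\pi$ be a group that contains a 3-manifold group with finite index. Then for every homomorphism $\varphi\colon\Lambda\to\pi$ there is a unique homomorphism $\psi\colon\Gamma\to\pi$ with $\psi f=\varphi$. Furthermore $\psi(\Gamma)=\varphi(\Lambda)$.
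\end{theorem}

Topology enters only through Proposition~\ref{prop:virtually-admissible}, which says that every finitely generated 3-manifold group has a finite-index subgroup that is residually poly-$\Z$ and free-by-(poly-$\Z$). The rest of the proof works for all groups with these two properties, see Theorem~\ref{thm:admissible}. The idea is to express each element of $\Gamma$ in terms of $\Lambda$ by means of ``Fox derivatives''. We first construct these in a division ring. We then observe that they become polynomials in each of a sequence of poly-$\Z$ quotients, and we prove that this forces them to lie in the group ring itself.

Finite generation of $\Gamma$ is essential in Theorem~\ref{thm:main}: by \cite{NS07} the inclusion $\pi\to\what{\pi}$ induces an isomorphism of profinite completions whenever $\pi$ is finitely generated. We do not decide whether a finitely generated 3-manifold group can have an infinitely generated subgroup whose inclusion induces such an isomorphism.

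\subsection*{Conventions}
Our 3-manifolds are connected. They can have boundary, and they need not be compact or orientable. Modules are left modules, and $I_G\subset\Z G$ is the augmentation ideal of a group $G$.

\section{Preliminaries}

\subsection{Poly-$\Z$ groups}

A group is \emph{poly-$\Z$} if it has a finite subnormal series whose quotients are infinite cyclic; the trivial group is allowed. This class contains the finitely generated torsion-free nilpotent groups, and it is closed under subgroups and extensions. Every non-trivial poly-$\Z$ group maps onto $\Z$, and every polycyclic group is residually finite. If $P$ is poly-$\Z$, then $\Q P$ is an iterated skew Laurent polynomial ring. It is therefore a Noetherian domain, and it has an Ore division ring of fractions $\DD(P)$.

The next lemma is a special case of results of Strebel \cite{St74}.

\begin{lemma}\label{lem:strebel}
Let $P\to P'$ be an epimorphism of poly-$\Z$ groups and let $A$ be a square matrix over $\Q P$. If the image of $A$ is invertible over $\DD(P')$, then $A$ is invertible over $\DD(P)$.
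\end{lemma}

\begin{proof}
We claim that a homomorphism $\alpha$ of free $\Q L$-modules, where $L$ is poly-$\Z$, is injective if $\Q\otimes_{\Q L}\alpha$ is injective. Choose $L'\lhd L$ with $L/L'=\langle t\rangle\cong\Z$. Then $\Q\otimes_{\Q L'}\alpha$ is a homomorphism of free $\Q[t^{\pm1}]$-modules that is injective modulo $t-1$. It is injective, since a non-zero element of its kernel could be divided by a maximal power of $t-1$. The claim follows by induction on the Hirsch length.

Apply the claim with $L=\ker(P\to P')$ to right multiplication by $A$ on $(\Q P)^n$. This map is thus injective, and clearing denominators shows that $A$ is invertible over $\DD(P)$.
\end{proof}

\subsection{Profinite completions and polycyclic quotients}\label{section:profinite}

Let $f\colon\Lambda\to\Gamma$ be a homomorphism of finitely generated groups. If $\what{f}$ is an isomorphism, then $f^*\colon\Hom(\Gamma,Q)\to\Hom(\Lambda,Q)$ is a bijection for every finite group $Q$. Consequently two homomorphisms from $\Gamma$ to a residually finite group coincide if they agree on $f(\Lambda)$. Furthermore, if $\beta$ is an epimorphism from $\Gamma$ to a finite group, then $\beta f$ is onto and $f\colon\ker(\beta f)\to\ker(\beta)$ again induces an isomorphism of profinite completions \cite[Lemmas~2.5 and~2.8]{BF17}.

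\begin{definition}
A homomorphism $f\colon\Lambda\to\Gamma$ of finitely generated groups is a \emph{solvable equivalence} if $f^*\colon\Hom(\Gamma,Q)\to\Hom(\Lambda,Q)$ is a bijection for every finite solvable group $Q$.
\end{definition}

For a solvable equivalence the above uniqueness statement holds for homomorphisms to residually polycyclic groups.

\begin{lemma}\label{lem:modules}
Let $f\colon\Lambda\to\Gamma$ be a solvable equivalence and let $\Gamma\to P$ be a homomorphism to a polycyclic group. Then $f$ induces an isomorphism
\[ \Z P\otimes_{\Z\Lambda}I_\Lambda\to\Z P\otimes_{\Z\Gamma}I_\Gamma.\]
\end{lemma}

\begin{proof}
Let $A$ be a finite $\Z P$-module and let $\ol{P}$ be the image of $P$ in $\Aut(A)$. Homomorphisms $\Z P\otimes_{\Z\Gamma}I_\Gamma\to A$ correspond to cocycles $\Gamma\to A$, that is, to lifts of $\Gamma\to\ol{P}$ to the finite solvable group $A\rtimes\ol{P}$. The same holds for $\Lambda$. So our map induces a bijection on $\Hom_{\Z P}(-,A)$ for every finite $A$.

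By the theorem of Jategaonkar \cite{Jat74} and Roseblade \cite{Ro76}, finitely generated abelian-by-polycyclic groups are residually finite. Hence every non-zero element of a finitely generated $\Z P$-module survives in a finite quotient module. Both of our modules are finitely generated. The cokernel has no non-zero finite quotient, so it is zero. An element of the kernel dies in every finite quotient of the source, so it is zero as well.
\end{proof}

\begin{lemma}\label{lem:polycyclic}
Let $f\colon\Lambda\to\Gamma$ be a solvable equivalence and let $\varphi\colon\Lambda\to P$ be an epimorphism onto a polycyclic group. Then there is a unique $\psi\colon\Gamma\to P$ with $\psi f=\varphi$.
\end{lemma}

\begin{proof}
Only existence is in question, and we use induction on the derived length of $P$. Let $\ol{P}$ be the quotient of $P$ by the last non-trivial term of its derived series. By induction $\Lambda\to\ol{P}$ extends to $\Gamma$. Denote the kernels by $\Lambda'\subset\Lambda$ and $\Gamma'\subset\Gamma$. There is a natural exact sequence
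\[0\to H_1(\Gamma';\Z)\to\Z\ol{P}\otimes_{\Z\Gamma}I_\Gamma\to I_{\ol{P}}\to0,\]
and similarly for $\Lambda$. By Lemma~\ref{lem:modules} the map $H_1(\Lambda';\Z)\to H_1(\Gamma';\Z)$ is an isomorphism, and hence so is $\Lambda/[\Lambda',\Lambda']\to\Gamma/[\Gamma',\Gamma']$. Since $\varphi(\Lambda')$ is abelian, $\varphi$ factors through $\Lambda/[\Lambda',\Lambda']$.
\end{proof}

\subsection{Admissible groups}

\begin{definition}
A finitely generated group $\pi$ is \emph{admissible} if
\begin{enumerate}
\item $\pi$ has a free normal subgroup $N$, possibly of infinite rank, such that $\pi/N$ is poly-$\Z$, and
\item $\pi$ is residually poly-$\Z$.
\end{enumerate}
\end{definition}

Finitely generated subgroups of admissible groups are admissible. Below we use that free groups and closed orientable surface groups are residually torsion-free nilpotent, by the theorems of Magnus and of Baumslag \cite{Ba62}.

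\begin{lemma}\label{lem:finite-index}
Let $U\lhd\pi$ be a subgroup of finite index that contains the kernel of a homomorphism from $\pi$ to a poly-$\Z$ group. If $g\in\pi$ lies outside $U$, or lies in $U$ and survives in a poly-$\Z$ quotient of $U$, then $g$ survives in a poly-$\Z$ quotient of $\pi$.
\end{lemma}

\begin{proof}
Let $N\subset U$ be the given kernel. If $g\notin U$, then $g$ survives in $\pi/N$. Otherwise choose $U'\lhd U$ with $g\notin U'$ and $U/U'$ poly-$\Z$. Intersecting $U'$ with its finitely many conjugates we can arrange that $U'\lhd\pi$. Then $\pi/(N\cap U')$ is an extension of a subgroup of $U/U'$ by $\pi/N$. So it is poly-$\Z$, and $g$ survives in it.
\end{proof}

\begin{lemma}\label{lem:closure}\
\begin{enumerate}
\item If $S\lhd\pi$ is the fundamental group of a closed orientable surface of positive genus and $\pi/S$ is poly-$\Z$, then $\pi$ is admissible.
\item The free product of two admissible groups is admissible.
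\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $S/S_k$ be the largest torsion-free nilpotent quotient of $S$ of class at most $k$. The subgroups $S_k$ are normal in $\pi$, they intersect trivially, and each $\pi/S_k$ is poly-$\Z$. The subgroup $S_1$ has infinite index in $S$, so it is free.

(2) Let $A\to P_A$ and $B\to P_B$ be poly-$\Z$ quotients with free kernels. The kernel of $A*B\to P_A\times P_B$ is free by the Kurosh subgroup theorem.

Now let $1\ne g\in A*B$. Looking at the normal form of $g$ we see that it survives in a free product of poly-$\Z$ quotients of $A$ and $B$. So we can assume that $A$ and $B$ are poly-$\Z$. For the same reason $g$ survives in $\ol{A}*\ol{B}$ for suitable finite quotients $\ol{A}$ and $\ol{B}$. The group $U=\ker(A*B\to\ol{A}\times\ol{B})$ contains $\ker(A*B\to A\times B)$, and its image in $\ol{A}*\ol{B}$ is a finitely generated free group. So Lemma~\ref{lem:finite-index} applies to $g$.
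\end{proof}

\subsection{Finite covers of 3-manifolds}

Denote by $\Heis$ the group of upper unitriangular $3\times3$-matrices over $\Z$, and by $\Heis_m$ its reduction modulo $m$. The group $\Heis$ has generators $X,Y$ such that $Z=[X,Y]$ generates the center and $[X,Y^s]=Z^s$ for all $s\in\Z$.

In the next proof one handle of each base surface is mapped to $\Heis$ in order to compensate for the boundary curves. The same device occurs in Wise's proof \cite{Wi26} that graph manifold groups are linear. The passage to finite edge groups is modeled on Hempel \cite{He87}.

\begin{lemma}\label{lem:graph}
Let $M$ be a closed 3-manifold that is cut by a non-empty family of tori into pieces $\Sigma_v\times S^1$, $v\in\VV$, where each $\Sigma_v$ is an orientable surface of positive genus. Suppose that the two sides of each torus belong to different pieces and that the two fibers on it are not parallel. Then $\pi=\pi_1(M)$ is admissible.
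\end{lemma}

\begin{proof}
We view $\pi$ as the fundamental group of a graph of groups. The vertex groups are $F_v\times\langle z_v\rangle$, where
\[F_v=\langle x_1,y_1,\dots,x_g,y_g,c_1,\dots,c_n\mid[x_1,y_1]\cdots[x_g,y_g]=c_1\cdots c_n\rangle\]
is free, and the edge groups $T_e\cong\Z^2$ at $v$ are the subgroups $\langle c_j,z_v\rangle$. If $e$ joins $v$ and $w$, then $\langle z_v,z_w\rangle$ has finite index in $T_e$. Let $d\geq1$ be a common multiple of these indices. For $u\in\VV$ there is then a unique homomorphism $\alpha_{u,e}\colon T_e\to\Z$ with $z_v\mapsto d\delta_{uv}$ and $z_w\mapsto d\delta_{uw}$.

We define $h_u\colon\pi\to\Heis$ as follows. On each $T_e$ it is given by $Z^{\alpha_{u,e}}$. This prescribes the images of $z_v$ and of the $c_j$ at every vertex $v$. If $c_1\cdots c_n$ is sent to $Z^s$, then we send $x_1$ to $X$, $y_1$ to $Y^s$, and the other $x_i,y_i$ to $1$. Stable letters are sent to $1$. All relations are respected. Let $h=(h_u)_u\colon\pi\to\Heis^{\VV}$. If $e$ joins $v$ and $w$, then $h(T_e)$ lies between $d\Z^2$ and $\Z^2$, where $\Z^2$ is the center of the product of the factors indexed by $v$ and $w$. In particular $h$ is injective on $T_e$.

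Thus $\ker(h)$ acts on the Bass--Serre tree with trivial edge stabilizers. Its vertex stabilizers meet the fiber subgroups trivially, so they embed in the groups $F_v$. Hence $\ker(h)$ is free, and the quotient $h(\pi)$ is poly-$\Z$.

It remains to show that each $1\ne a\in\pi$ survives in a poly-$\Z$ quotient. Fix a prime $p\nmid d$ and let $m>1$ be a power of $p$. Write $O_v=F_v/\langle\!\langle c_1^m,\dots,c_n^m\rangle\!\rangle$. This is a cocompact Fuchsian group. Each $c_j$ has order $m$ in it, and every torsion element is conjugate to a power of some $c_j$. The quotient $\pi_m$ of $\pi$ by the normal closure of the groups $mT_e$ is therefore the fundamental group of a graph of groups with vertex groups $O_v\times\Z/m$ and edge groups $T_e/mT_e$.

We claim that $a$ survives in $\pi_m$ if $m$ is large. Every non-trivial element of $F_v$ survives in a finite $p$-group, and hence in $O_v$ for all large $m$. If $x\in F_v\setminus\langle c_j\rangle$, then $[x,c_j]\ne1$, so for large $m$ the image of $x$ in $O_v$ lies outside $\langle c_j\rangle$. Thus, for large $m$, a given non-trivial element of a vertex group stays non-trivial, and a given element outside an edge group stays outside. So a reduced word representing $a$ stays reduced in $\pi_m$, which proves the claim.

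Fix such an $m$. The map $h$ induces a map $\pi_m\to\Heis_m^{\VV}$, which is injective on the edge groups because $m$ is prime to $d$. Its kernel $\ol{U}$ thus acts on the Bass--Serre tree of $\pi_m$ with trivial edge stabilizers. The vertex stabilizers in $\ol{U}$ are torsion-free, because all torsion of $O_v\times\Z/m$ is conjugate into edge groups. So they are isomorphic to torsion-free finite-index subgroups of the $O_v$. It follows that $\ol{U}$ is a free product of finitely many closed orientable surface groups and copies of $\Z$. By Lemma~\ref{lem:closure} it is residually poly-$\Z$. The preimage $U\subset\pi$ of $\ol{U}$ is normal of finite index and contains $\ker(h)$. We conclude by Lemma~\ref{lem:finite-index}.
\end{proof}

The following proposition should be compared with the results on elementary amenable quotients of 3-manifold groups in \cite{FST17,KL23}.

\begin{proposition}\label{prop:virtually-admissible}
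Every finitely generated 3-manifold group is virtually admissible.
\end{proposition}

\begin{proof}
By passing to the orientation cover and to a Scott core \cite{Sc73} we can assume that the manifold $M$ is compact and orientable. Since $M$ is a retract of its double, we can also assume that it is closed. If $A'\lhd A$ and $B'\lhd B$ are admissible subgroups of finite index, then the kernel of $A*B\to A/A'\times B/B'$ is a free product of finitely many copies of $A'$, $B'$ and $\Z$. It is admissible by Lemma~\ref{lem:closure}. So we can assume that $M$ is prime.

We now use geometrization, for which we refer to \cite[Chapter~1]{AFW15}. Closed hyperbolic manifolds are virtually fibered by Agol \cite{Ag13}, and so are mixed manifolds by Przytycki--Wise \cite[Corollary~1.3]{PW18}. After passing to a finite cover we are therefore in one of the following cases.

(a) $M$ is $S^3$ or $S^1\times S^2$. There is nothing to prove.

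(b) $M$ fibers over $S^1$ with fiber a closed orientable surface of positive genus. Then Lemma~\ref{lem:closure}(1) applies.

(c) $M$ is an oriented circle bundle over a closed orientable surface $\Sigma$ of positive genus. Then $\pi_1(M)$ is generated by elements $x_i,y_i$ and a central element $z$ subject to a relation $\prod_i[x_i,y_i]=z^s$. Sending $x_1,y_1,z$ to $X,Y^s,Z$ and the other generators to $1$ gives a map to $\Heis$ that is injective on $\langle z\rangle$. So $\pi_1(M)$ embeds in $\pi_1(\Sigma)\times\Heis$, which is admissible by Lemma~\ref{lem:closure}(1).

(d) $M$ is a non-geometric graph manifold. By Kapovich--Leeb \cite[Lemma~2.1]{KL98} it has a finite cover all of whose JSJ-components are products of $S^1$ with orientable surfaces of genus at least two. Adjacent fibers are not parallel. A further cover of degree at most two, pulled back from the JSJ-graph, makes this graph bipartite. Now Lemma~\ref{lem:graph} applies.
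\end{proof}

\subsection{The division ring of a chain of poly-$\Z$ quotients}\label{section:division}

Let $G$ be a group with a chain of normal subgroups
\[K=G_0\supset G_1\supset G_2\supset\cdots,\qquad\textstyle\bigcap_kG_k=1,\]
such that each $P_k=G/G_k$ is poly-$\Z$. For a subgroup $H\subset K$ we denote its image in $P_k$ by $H_k$. Fix a non-principal ultrafilter $\UU$ on $\mathbb{N}$; ``almost all $k$'' refers to $\UU$. We consider the ultraproducts
\[R^*=\prod\nolimits_{\UU}\Q K_k\ \subset\ \DD^*=\prod\nolimits_{\UU}\DD(K_k).\]
The ring $\DD^*$ is a division ring, and the natural map $\Q K\to R^*$ is injective. Let $D\subset\DD^*$ be the division subring generated by $\Q K$. The conjugation action of $G$ on $K$ induces actions on $\DD(K_k)$, on $\DD^*$ and on $D$.

The next lemma is an instance of Cohn's theory of specializations \cite{Co95}. The underlying comparison of ranks appears in \cite{Jai21}.

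\begin{lemma}\label{lem:specialization}
For each $k$ there are a $G$-invariant subring $O_k$ with $\Q K\subset O_k\subset D$ and a $G$-equivariant ring homomorphism $s_k\colon O_k\to\DD(K_k)$ extending $\Q K\to\Q K_k$, such that each element of $D$ lies in $O_k$ for almost all $k$.
\end{lemma}

\begin{proof}
Call a square matrix over $\Q K$ \emph{$k$-regular} if it becomes invertible over $\DD(K_k)$. By Lemma~\ref{lem:strebel} a $k$-regular matrix is $j$-regular for all $j\geq k$. So it is invertible over $\DD^*$ and hence over $D$. Conversely, a matrix that is invertible over $D$ is $k$-regular for almost all $k$.

Let $O_k$ be the set of all $vA^{-1}w\in D$, where $A$ is $k$-regular, $v$ is a row over $\Q K$ and $w$ is a column over $\Q K$. Sums and products of such elements are again of this form, as one sees from the matrices
\[\begin{pmatrix}A&0\\0&A'\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}A&-wv'\\0&A'\end{pmatrix}.\]
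Define $s_k$ by evaluating $vA^{-1}w$ in $\DD(K_k)$. Over a division ring in which $A$ is invertible, the matrix $A^+=\left(\begin{smallmatrix}A&w\\v&0\end{smallmatrix}\right)$ is invertible if and only if $vA^{-1}w\ne0$. So if $vA^{-1}w$ is non-zero in $\DD(K_k)$, then $A^+$ is $k$-regular, and $vA^{-1}w$ is non-zero in $D$. This shows that $s_k$ is well defined. It is clearly an equivariant ring homomorphism.

Finally, if $vA^{-1}w\ne0$, then $-(vA^{-1}w)^{-1}$ is an entry of $(A^+)^{-1}$. So the elements $vA^{-1}w$ with $A$ invertible over $D$ form a division ring, which has to be $D$. This gives the last statement.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We reduce Theorem~\ref{thm:main} in three steps to two propositions about the division ring $D$, and then we prove these propositions.

\subsection{Proof of Theorem~\ref{thm:main} - reduction to Theorem~\ref{thm:extension}}

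By Proposition~\ref{prop:virtually-admissible} the groups in Theorem~\ref{thm:main} are residually finite. Lattices in $\operatorname{SL}_2(\mathbb{C})$ are among them by Selberg's lemma.

Let $f\colon\Lambda\to\Gamma$ be as in Problem~\ref{problem}, and suppose that one of the two groups is virtually a 3-manifold group. Since $f$ is injective, and since subgroups of 3-manifold groups are 3-manifold groups, in either case $\Lambda$ is virtually a 3-manifold group. Theorem~\ref{thm:extension}, applied to the identity of $\Lambda$, provides $\psi\colon\Gamma\to\Lambda$ with $\psi f=\operatorname{id}_\Lambda$. The endomorphisms $f\psi$ and $\operatorname{id}_\Gamma$ of the residually finite group $\Gamma$ agree on $f(\Lambda)$. So they are equal, and $f$ is an isomorphism.

\subsection{Proof of Theorem~\ref{thm:extension} - reduction to admissible groups}

We will deduce Theorem~\ref{thm:extension} from the following result, which needs only the finite solvable quotients.

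\begin{theorem}\label{thm:admissible}
Let $f\colon\Lambda\to\Gamma$ be a solvable equivalence and let $\varphi\colon\Lambda\to\pi$ be an epimorphism onto an admissible group. Then there is a unique homomorphism $\psi\colon\Gamma\to\pi$ with $\psi f=\varphi$.
\end{theorem}

Let $f$, $\pi$ and $\varphi$ be as in Theorem~\ref{thm:extension}. By Proposition~\ref{prop:virtually-admissible} every finitely generated subgroup of $\pi$ is virtually admissible, and in particular residually finite. Any two extensions of $\varphi$ take values in one such subgroup, so they agree.

For existence we replace $\pi$ by $\varphi(\Lambda)$ and argue as in \cite[Proposition~3.1]{JL24}. Choose an admissible subgroup $\pi'\lhd\pi$ of finite index. The map $\Lambda\to\pi/\pi'$ extends to $\Gamma$. Let $\Lambda'$ and $\Gamma'$ be the kernels of these two maps, so that $\Gamma=\Gamma'f(\Lambda)$ and $f^{-1}(\Gamma')=\Lambda'$. As recalled in Section~\ref{section:profinite}, the map $f\colon\Lambda'\to\Gamma'$ induces an isomorphism of profinite completions. By Theorem~\ref{thm:admissible} the restriction $\varphi|_{\Lambda'}$ extends to $\psi'\colon\Gamma'\to\pi'$. For $\lambda\in\Lambda$ and $\gamma\in\Gamma'$ we have
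\[\psi'\big(f(\lambda)\gamma f(\lambda)^{-1}\big)=\varphi(\lambda)\psi'(\gamma)\varphi(\lambda)^{-1},\]
because both sides are homomorphisms in $\gamma$ that agree on $f(\Lambda')$. Hence $\psi(\gamma f(\lambda))=\psi'(\gamma)\varphi(\lambda)$ is a well-defined homomorphism $\Gamma\to\varphi(\Lambda)$ with $\psi f=\varphi$.

\begin{remark}
These two reductions apply to any virtually admissible group, so every such group is left and right Grothendieck rigid. Examples are limit groups, which are free-by-(torsion-free nilpotent) by \cite{Ko10}, and mapping tori of automorphisms of finitely generated free groups. In the definition of admissibility one cannot allow $\pi/N$ to be free. Indeed, Bridson \cite[Theorem~A]{Br23} constructs a finitely generated free-by-free subgroup of the residually poly-$\Z$ group $(F_4*\Z^3)\times F_4$ whose inclusion induces an isomorphism of profinite completions. It is a proper subgroup, since its cohomological dimension is at most two.
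\end{remark}

\subsection{Proof of Theorem~\ref{thm:admissible} - reduction to two propositions}

The following two propositions refer to the setting of Section~\ref{section:division}.

\begin{proposition}\label{prop:vanishing}
Let $\MM$ be a finitely generated $\Q G$-module such that $\Q P_k\otimes_{\Q G}\MM=0$ for all $k$. Then $D\otimes_{\Q K}\MM=0$.
\end{proposition}

\begin{proposition}\label{prop:integrality}
We have $D\cap R^*=\Q K$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:admissible}]
Uniqueness holds because $\pi$ is residually polycyclic. Since $\pi$ is countable and admissible, there is a chain $N=N_0\supset N_1\supset\cdots$ of normal subgroups with trivial intersection such that $N$ is free and each $P_k=\pi/N_k$ is poly-$\Z$. By Lemma~\ref{lem:polycyclic} the maps $\Lambda\to P_k$ extend uniquely, and hence compatibly, to $\Gamma$. We obtain a homomorphism $\psi\colon\Gamma\to\varprojlim P_k$ with $\psi f=\varphi$. Its image $G$ contains $\pi$, and we have to show that $G=\pi$.

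Put $G_k=\ker(G\to P_k)$ and $K=G_0$. This is the setting of Section~\ref{section:division}, and we have $G=K\pi$ and $K_k=N/N_k$. Consider the finitely generated $\Q G$-module
\[V=\Q G\otimes_{\Z\Gamma}I_\Gamma\]
and the cocycle $\delta\colon\Gamma\to V$ given by $\delta(\gamma)=1\otimes(\gamma-1)$. Let $V_0$ be the $\Q K$-span of $\delta(f(\Lambda))$. This is a $\Q G$-submodule, since $G=K\pi$ and
\[\varphi(\lambda')\,\delta(f(\lambda))=\delta(f(\lambda'\lambda))-\delta(f(\lambda')).\]
By Lemma~\ref{lem:modules} we have $\Q P_k\otimes_{\Q G}(V/V_0)=0$ for all $k$. So Proposition~\ref{prop:vanishing} gives $D\otimes_{\Q K}(V/V_0)=0$.

Now fix $\gamma\in\Gamma$. We have just seen that there are finitely many $d_j\in D$ and $\lambda_j\in\Lambda$ with
\begin{equation}\label{eq:fox}
1\otimes\delta(\gamma)=\sum\nolimits_jd_j\otimes\delta(f(\lambda_j))\quad\text{in }D\otimes_{\Q K}V.
\end{equation}
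Since $N$ is a free group, $I_\pi$ is a free $\Z N$-module. A basis $\mathcal{B}$ consists of the elements $x-1$, where $x$ runs through a free basis of $N$ and through a set of representatives of the non-trivial cosets of $N$. We write
\[\varphi(\lambda_j)-1=\sum\nolimits_{b\in\mathcal{B}}n_{jb}\,b\quad\text{with }n_{jb}\in\Z N,\qquad u_b=\sum\nolimits_jd_jn_{jb}\in D.\]
Only finitely many $u_b$ are non-zero.

We claim that each $u_b$ lies in $\Q K$. For every $k$, Lemma~\ref{lem:modules} provides a $\Q G$-linear map
\[V\to\Q P_k\otimes_{\Z\Gamma}I_\Gamma\cong\Q P_k\otimes_{\Z\Lambda}I_\Lambda\to\Q P_k\otimes_{\Z\pi}I_\pi=\Q K_k\otimes_{\Z N}I_\pi.\]
The target is a free $\Q K_k$-module with basis $\mathcal{B}$. Taking the $b$-coordinate for all $k$ at once gives a $\Q K$-linear map $\theta_b\colon V\to R^*$ with $\theta_b(\delta(f(\lambda_j)))=n_{jb}$. Apply to \eqref{eq:fox} the map $D\otimes_{\Q K}V\to\DD^*$ given by $d\otimes v\mapsto d\,\theta_b(v)$. The result is $u_b=\theta_b(\delta(\gamma))\in R^*$. So the claim follows from Proposition~\ref{prop:integrality}.

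Finally we apply to \eqref{eq:fox} the map induced by $V\to\Q G$, $g\otimes x\mapsto g\psi(x)$. Using the claim we obtain
\[1\otimes(\psi(\gamma)-1)=\sum\nolimits_bu_b\otimes b=1\otimes\sum\nolimits_bu_bb\quad\text{in }D\otimes_{\Q K}\Q G.\]
As $\Q G$ is a free $\Q K$-module, it embeds in $D\otimes_{\Q K}\Q G$. Hence $\psi(\gamma)-1$ lies in $\Q G\cdot I_\pi$. So it annihilates the trivial coset in $\Q[G/\pi]$, which means that $\psi(\gamma)\in\pi$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:vanishing}}

We equip $DG=D\otimes_{\Q K}\Q G$ with the crossed product ring structure
\[(d\otimes g)(d'\otimes g')=d\,(gd'g^{-1})\otimes gg'.\]
Let $H$ be a subgroup with $K\subset H\subset G$, and let $O$ be a $G$-invariant subring with $\Q K\subset O\subset D$. Then $OH=\bigoplus_hOh$, where $h$ runs through coset representatives of $K$ in $H$, is a subring of $DG$. Since $H/K$ is poly-$\Z$, the ring $DH$ is an iterated skew Laurent polynomial ring over $D$. In particular it is Noetherian.

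The module $\MM$ need not be finitely presented. The following lemma compensates for this. It is a version of P.~Hall's generic freeness argument \cite{Ha59}.

\begin{lemma}\label{lem:generic}
Let $K\subset H\subset G$ and let $J$ be a $DH$-submodule of $(DH)^r$. There are a finite set $X\subset J$ and a set $B\subset(\Q H)^r$ such that the following hold:
\begin{enumerate}
\item $B$ is $D$-linearly independent modulo $J$,
\item if $O$ is a $G$-invariant subring with $\Q K\subset O\subset D$ and $X\subset(OH)^r$, then $(OH)^r=O\cdot B+OH\cdot X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the Hirsch length of $H/K$. If $H=K$, let $B$ be a subset of the standard basis that projects to a basis of $D^r/J$, and let $X$ consist of the relations that express the other standard basis vectors in terms of $B$.

Otherwise choose $K\subset H'\lhd H$ and $t\in H$ such that $H/H'$ is infinite cyclic and generated by $t$. With $W=(DH')^r$ we have $(DH)^r=\bigoplus_{n\in\Z}t^nW$, and we refer to $n$ as the degree. For an interval $I$ let $W_I=\bigoplus_{n\in I}t^nW$. Define $DH'$-submodules of $W$ by
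\begin{align*}
J_n&=\{w\in W\mid t^nw\in J+W_{[0,n-1]}\}\qquad(n\geq0),\\
J_-&=\{w\in W\mid w\in J+W_{[1,\infty)}\}.
\end{align*}
Multiplication by $t$ shows that $J_n\subset J_{n+1}$. So there is an $m$ with $J_n=J_m$ for all $n\geq m$. The induction hypothesis provides pairs $(X_n,B_n)$ for the modules $J_n$ with $0\leq n\leq m$, and a pair $(X_-,B_-)$ for $J_-$. For each $x\in X_n$ choose $\wti{x}\in J\cap(t^nx+W_{[0,n-1]})$, and for each $x\in X_-$ choose $\wti{x}\in J\cap(x+W_{[1,\infty)})$. Let $X$ be the set of all the chosen elements and let
\[B=\bigcup_{n<0}t^nB_-\ \cup\ \bigcup_{n\geq0}t^nB_{\min(n,m)}.\]

Suppose that a non-trivial $D$-linear combination of $B$ lies in $J$. If it involves a negative degree, then its part of lowest degree contradicts the independence of $B_-$ modulo $J_-$. If not, then its part of highest degree $n$ contradicts the independence of $B_{\min(n,m)}$ modulo $J_n$. This proves (1).

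Let $O$ be as in (2). Comparing degrees we see that $X_-$ and all $X_n$ lie in $(OH')^r$. We reduce a given $v\in(OH)^r$ to zero by subtracting elements of $O\cdot B+OH\cdot X$. Suppose first that the lowest part of $v$ is $t^nw$ with $n<0$. By induction
\[w=\beta+\sum\nolimits_{x\in X_-}a_xx\quad\text{with }\beta\in O\cdot B_-,\ a_x\in OH'.\]
Subtracting $t^n(\beta+\sum a_x\wti{x})$ removes this part and changes only parts of higher degree. After finitely many steps $v$ lies in $W_{[0,\infty)}$. Now let $t^nw$ be the highest part of $v$ and put $l=\min(n,m)$. We have
\[w=\beta+\sum\nolimits_{x\in X_l}a_xx\quad\text{with }\beta\in O\cdot B_l,\ a_x\in OH'.\]
Subtracting $t^n(\beta+\sum a_xt^{-l}\wti{x})$ removes this part and changes only parts whose degree lies in $[n-l,n-1]\subset[0,n-1]$. After finitely many steps we reach zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanishing}]
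A choice of $r$ generators of $\MM$ gives an identification
\[C:=D\otimes_{\Q K}\MM=DG\otimes_{\Q G}\MM=(DG)^r/J.\]
Let $X$ and $B$ be as in Lemma~\ref{lem:generic}. By Lemma~\ref{lem:specialization} we can fix a $k$ with $X\subset(O_kG)^r$. Let $L\subset C$ be the image of $(O_kG)^r$. By Lemma~\ref{lem:generic} it is a free $O_k$-module with basis $B$. It is also generated over $O_k$ by the image of $\MM$.

The kernel $\mathfrak{m}$ of $s_k\colon O_k\to\DD(K_k)$ is a proper $G$-invariant ideal, and it contains $g-1$ for all $g\in G_k$. So $L/\mathfrak{m}L$ is a $\Q G$-module on which $G_k$ acts trivially. The map $\MM\to L/\mathfrak{m}L$ thus factors through $\Q P_k\otimes_{\Q G}\MM=0$. It follows that $L=\mathfrak{m}L$. Since $L$ is free on $B$, the set $B$ is empty. Hence $L=0$ and $C=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:integrality}}

We use induction on the complexity of a rational expression. This method is due to Hughes \cite{Hu70}, see also \cite{DHS04}. We give a self-contained version in which complexities are ordinals.

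We denote by $\oplus$ the natural sum of ordinals, which is strictly increasing in each variable. The ordinals below $\omega^\alpha$ are closed under $\oplus$. Let $\alpha\mapsto\varepsilon_\alpha$ be the increasing enumeration of the solutions of $\omega^\varepsilon=\varepsilon$. Then $\varepsilon_\alpha\geq\alpha$, and the ordinals below $\varepsilon_\alpha$ are closed under $\oplus$ and under $\beta\mapsto\omega^\beta$.

An \emph{expression} is a formal term that is built from \emph{atoms} $(a,g)\in\Q\times K$ by sums, products and inverses. We define recursively its \emph{value} $|e|\in D$, its \emph{support} $S(e)\subset K$ and its \emph{complexity} $c(e)$ by the following table. An inverse may be formed only if the value is non-zero.
\[
\begin{array}{c|c|c|c}
e&|e|&S(e)&c(e)\\\hline
(a,g)&ag&\{g\}&1\\
e'+e''&|e'|+|e''|&S(e')\cup S(e'')&c(e')\oplus c(e'')\\
e'e''&|e'|\,|e''|&S(e')S(e'')&\omega^{c(e')\oplus c(e'')}\\
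(e')^{-1}&|e'|^{-1}&S(e')^{-1}&\varepsilon_{c(e')}
\end{array}
\]
Supports are finite and non-empty, and every element of $D$ is the value of an expression.

Given $g,h\in K$ we can move the factors of $\pm g\,e\,h$ into the atoms of $e$. This gives an expression of the same shape, and hence of the same complexity, with value $\pm g|e|h$ and support $gS(e)h$.

\begin{lemma}\label{lem:atoms}
If $S(e)$ lies in a subgroup $H\subset K$, then there is an expression with the same value, support and complexity as $e$ all of whose atoms lie in $\Q\times H$.
\end{lemma}

\begin{proof}
We use induction on the size of $e$. Atoms, sums and inverses are immediate. If $e=e'e''$, choose $g\in S(e'')$ and replace $e$ by $(e'g)(g^{-1}e'')$. The supports of both factors lie in $H$, because $S(e')S(e'')\subset H$.
\end{proof}

Let $H\subset K$ be a non-trivial finitely generated subgroup. For large $k$ the poly-$\Z$ group $H_k$ is non-trivial. So there is an epimorphism $\chi\colon H\to\Z$ that factors through $H_k$ for all large $k$. Put $H'=\ker(\chi)$, choose $t\in H$ with $\chi(t)=1$, and let
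\[E=\prod\nolimits_{\UU}\DD(H'_k)\subset\DD^*.\]
For large $k$ the element $t$ normalizes $\DD(H'_k)$, and its powers are linearly independent over this division ring. Hence $E$ and $t^{\pm1}$ generate a skew Laurent polynomial ring $E[t^{\pm1}]\subset\DD^*$, which contains $\Q H$. Its Ore division ring of fractions $E(t)\subset\DD^*$ embeds in the ring of skew Laurent series $E(\!(t)\!)$. Thus every $u\in E(t)$ has an expansion $u=\sum_{n\geq n_0}u_{(n)}$ with \emph{components} $u_{(n)}\in Et^n\subset\DD^*$.

\begin{lemma}\label{lem:components}
Let $e$ be an expression whose atoms lie in $\Q\times H$. Then each component of $|e|$ is the value of an expression of complexity at most $c(e)$. If $\chi$ is not constant on $S(e)$, then this complexity can be taken to be less than $c(e)$.
\end{lemma}

\begin{proof}
If $\chi$ is constant on $S(e)$, then it is constant on the support of every subexpression, and so $|e|\in Et^n$ for some $n$. The components are then $|e|$ and $0$, and there is nothing to prove. So assume that $\chi$ is not constant on $S(e)$. In particular $c(e)>1$, which takes care of all zero components. We use induction on the size of $e$.

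Let $e=e'+e''$. If $\chi$ is constant on $S(e')$ and on $S(e'')$, then the two constants differ, and the non-zero components of $|e|$ are among $|e'|$ and $|e''|$. Otherwise we use $|e|_{(n)}=|e'|_{(n)}+|e''|_{(n)}$, the induction hypothesis and the strict monotonicity of $\oplus$.

Let $e=e'e''$. Then $\chi$ is non-constant on $S(e')$ or on $S(e'')$. Each component of $|e|$ is a finite sum of products $|e'|_{(i)}|e''|_{(j)}$. By induction these products are values of expressions of complexity less than $c(e)=\omega^{c(e')\oplus c(e'')}$. The same then holds for their sum.

Let $e=(e')^{-1}$. Then $\chi$ is non-constant on $S(e')$. If $v$ is the lowest non-zero component of $|e'|$, then
\[|e|=\sum\nolimits_{j\geq0}\big(-v^{-1}(|e'|-v)\big)^jv^{-1}.\]
So each component of $|e|$ is a finite sum of products of $\pm v^{-1}$ and of components of $|e'|$. By induction the components of $|e'|$, including $v$, are values of expressions of complexity less than $c(e')$. Hence all factors are values of expressions of complexity less than $c(e)=\varepsilon_{c(e')}$. This bound is preserved under finite sums and products.
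\end{proof}

\begin{lemma}\label{lem:finite-expansion}
If $u\in E(t)\cap R^*$, then $u$ has only finitely many non-zero components, and they all lie in $R^*$.
\end{lemma}

\begin{proof}
We can assume that $u\ne0$. Write $qu=p$ with non-zero $p,q\in E[t^{\pm1}]$. Choose representing sequences $u_k\in\Q K_k$ and $p_k,q_k\in\DD(H'_k)[t^{\pm1}]$. For almost all $k$ we have $q_ku_k=p_k$, and $p_k$ and $q_k$ have the same highest and lowest degrees as $p$ and $q$.

Fix such a $k$. After multiplying on the left by a non-zero element of $\Q H'_k$ we can assume that $p_k,q_k\in\Q H_k$. Decompose $u_k$ according to the cosets $H_kg$. Since $\Q K_k$ is a domain, the equation $q_ku_k=p_k$ shows that $u_k\in\Q H_k$. Highest and lowest degrees are additive in $\Q H_k=\Q H'_k[t^{\pm1}]$. So the degrees occurring in $u_k$ lie in a finite interval that depends only on $p$ and $q$. Taking the part of degree $n$ of each $u_k$, we write $u$ as a finite sum of elements of $Et^n\cap R^*$. These are the components of $u$.
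\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:integrality}]
Clearly $\Q K\subset D\cap R^*$. We show by transfinite induction on $c(e)$ that $|e|\in R^*$ implies $|e|\in\Q K$. After multiplying $e$ by an element of $K$ we can assume that $1\in S(e)$. Let $H$ be the subgroup generated by $S(e)$. By Lemma~\ref{lem:atoms} we can assume that all atoms of $e$ lie in $\Q\times H$. If $H$ is trivial, then $|e|\in\Q$.

Otherwise choose $\chi\colon H\to\Z$ as above. It is not constant on $S(e)$, since this set contains $1$ and generates $H$. By Lemma~\ref{lem:finite-expansion} the element $|e|$ is the sum of finitely many components, all of which lie in $R^*$. By Lemma~\ref{lem:components} they are values of expressions of complexity less than $c(e)$. So they lie in $\Q K$ by induction, and therefore $|e|\in\Q K$.
\end{proof}

This completes the proofs of Theorems~\ref{thm:admissible}, \ref{thm:extension} and~\ref{thm:main}.

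\begin{thebibliography}{AFW15}

\bibitem[Ag13]{Ag13}
I. Agol, {\em The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013), 1045--1087.

\bibitem[AFW15]{AFW15}
M. Aschenbrenner, S. Friedl and H. Wilton, {\em 3-manifold groups}, EMS Series of Lectures in Mathematics, 2015.

\bibitem[Ba62]{Ba62}
G. Baumslag, {\em On generalised free products}, Math. Z. 78 (1962), 423--438.

\bibitem[BF17]{BF17}
M. Boileau and S. Friedl, {\em Grothendieck rigidity of 3-manifold groups}, arXiv preprint (2017); Groups Geom. Dyn. 13 (2019).

\bibitem[Br23]{Br23}
M. Bridson, {\em Profinite completions of free-by-free groups contain everything}, arXiv:2312.06539.

\bibitem[BG04]{BG04}
M. Bridson and F. Grunewald, {\em Grothendieck's problems concerning profinite completions and representations of groups}, Ann. of Math. 160 (2004), 359--373.

\bibitem[Ca12]{Ca12}
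W. Cavendish, {\em Finite-sheeted covering spaces and solenoids over 3-manifolds}, PhD thesis, Princeton University, 2012.

\bibitem[Co95]{Co95}
P. M. Cohn, {\em Skew fields. Theory of general division rings}, Cambridge University Press, 1995.

\bibitem[DHS04]{DHS04}
W. Dicks, D. Herbera and J. S\'anchez, {\em On a theorem of Ian Hughes about division rings of fractions}, Comm. Algebra 32 (2004), 1127--1149.

\bibitem[FST17]{FST17}
S. Friedl, K. Schreve and S. Tillmann, {\em Thurston norm via Fox calculus}, Geom. Topol. 21 (2017), 3759--3784.

\bibitem[Gr70]{Gr70}
A. Grothendieck, {\em Repr\'esentations lin\'eaires et compactification profinie des groupes discrets}, Manuscripta Math. 2 (1970), 375--396.

\bibitem[Ha59]{Ha59}
P. Hall, {\em On the finiteness of certain soluble groups}, Proc. London Math. Soc. (3) 9 (1959), 595--622.

\bibitem[He87]{He87}
J. Hempel, {\em Residual finiteness for 3-manifolds}, in Combinatorial group theory and topology, Ann. of Math. Stud. 111 (1987), 379--396.

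\bibitem[Hu70]{Hu70}
I. Hughes, {\em Division rings of fractions for group rings}, Comm. Pure Appl. Math. 23 (1970), 181--188.

\bibitem[Jai21]{Jai21}
A. Jaikin-Zapirain, {\em The universality of Hughes-free division rings}, Selecta Math. 27 (2021), Paper No. 74.

\bibitem[JL24]{JL24}
A. Jaikin-Zapirain and A. Lubotzky, {\em Some remarks on Grothendieck pairs}, arXiv:2401.02229.

\bibitem[Jat74]{Jat74}
A. V. Jategaonkar, {\em Integral group rings of polycyclic-by-finite groups}, J. Pure Appl. Algebra 4 (1974), 337--343.

\bibitem[KL98]{KL98}
M. Kapovich and B. Leeb, {\em 3-manifold groups and nonpositive curvature}, Geom. Funct. Anal. 8 (1998), 841--852.

\bibitem[KL23]{KL23}
D. Kielak and M. Linton, {\em Group rings of three-manifold groups}, arXiv:2303.15907.

\bibitem[Ko10]{Ko10}
D. Kochloukova, {\em On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010), 1--19.

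\bibitem[LR11]{LR11}
D. Long and A. Reid, {\em Grothendieck's problem for 3-manifold groups}, Groups Geom. Dyn. 5 (2011), 479--499.

\bibitem[NS07]{NS07}
N. Nikolov and D. Segal, {\em On finitely generated profinite groups I: Strong completeness and uniform bounds}, Ann. of Math. 165 (2007), 171--238.

\bibitem[PT86]{PT86}
V. Platonov and O. Tavgen', {\em On the Grothendieck problem of profinite completions of groups}, Dokl. Akad. Nauk SSSR 288 (1986), 1054--1058.

\bibitem[PW18]{PW18}
P. Przytycki and D. Wise, {\em Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018), 319--347.

\bibitem[Ro76]{Ro76}
J. E. Roseblade, {\em Applications of the Artin--Rees lemma to group rings}, Symposia Math. 17 (1976), 471--478.

\bibitem[Sc73]{Sc73}
P. Scott, {\em Compact submanifolds of 3-manifolds}, J. London Math. Soc. (2) 7 (1973), 246--250.

\bibitem[St74]{St74}
R. Strebel, {\em A homological approach to the derived series of a group}, Comment. Math. Helv. 49 (1974), 302--332.

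\bibitem[Su23]{Su23}
H. Sun, {\em All finitely generated 3-manifold groups are Grothendieck rigid}, Groups Geom. Dyn. 17 (2023); arXiv:2103.00547.

\bibitem[Wi26]{Wi26}
D. Wise, {\em Linearity of graph-manifold groups}, arXiv:2610.13801.

\bibitem[Xu26]{Xu26}
X. Xu, {\em Profinite rigidity in lattices of $\operatorname{PSL}(2,\mathbb{C})$}, arXiv:2608.07350.

\end{thebibliography}
\end{document}
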